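# Flow equivalence of sofic shifts is decidable, and Markov–Dyck shifts determine their graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a complete algebraic invariant for flow equivalence of arbitrary sofic shifts and prove that this relation is decidable. We also prove that the Markov–Dyck shifts of two strongly connected graphs, other than cycles, are conjugate only if the graphs are isomorphic.

## 1. Introduction

Krieger and Matsumoto [KM1] study shifts defined by a semigroup with zero: a sequence is allowed when each of its blocks has nonzero product. Graph inverse semigroups give the Markov–Dyck shifts $D_G$, whose zeta functions they express by determinants. Finite semigroups give exactly the sofic shifts. The question behind such computations is classification. We settle it for sofic shifts up to flow equivalence, and for Markov–Dyck shifts up to conjugacy.

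**Previous results.** Franks [F] classified irreducible shifts of finite type up to flow equivalence. Huang and Boyle treated the reducible case [B, BH], and Boyle and Steinberg [BS] proved it decidable.

For sofic shifts, Costa and Steinberg [CS] showed that the Karoubi envelope of the syntactic semigroup is a flow invariant. It is not complete. Boyle, Carlsen and Eilers [BCE1] classified the irreducible sofic shifts of point extension type, by reduction to an equivariant problem whose decidability they left open. To my knowledge, neither a general classification nor a decision procedure was known, even for irreducible sofic shifts.

For Markov–Dyck shifts, conjugacy was known to force isomorphism of the graphs when all in-degrees are at least two [CS, K], and for several special families [KM2, HK].

**New results.** The terms in Theorem A are defined in Section 2.

**Theorem A.** *Every nonempty sofic shift has an effectively computable presentation $(\mathcal C,\Lambda)$. Two sofic shifts with presentations $(\mathcal C,\Lambda)$ and $(\mathcal C',\Lambda')$ are flow equivalent if and only if there are an isomorphism $\theta:\mathcal C\to\mathcal C'$ matching the cycle objects and a simple oriented homotopy equivalence*
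$$\theta(I-A_\Lambda)\longrightarrow I-A_{\Lambda'}.$$

**Theorem B.** *There is an algorithm that decides whether two sofic shifts, given by finite labelled graphs, are flow equivalent.*

Neither theorem assumes irreducibility.

**Theorem C.** *Let $G,H$ be finite strongly connected directed graphs that have edges and are not cycles. Then $D_G$ and $D_H$ are topologically conjugate if and only if $G\cong H$.*

Cycles must be excluded: those of lengths 2 and 4 give conjugate shifts of finite type.

**Sources of ideas.** The Karoubi envelope comes from [CS]. The integral semigroup ring was used for shift equivalence by Boyle and Krieger [BK], and [BCE1] suggests that framework for flow equivalence. Realizing row operations by flow equivalences follows [F, B]. Lemma 3.2 combines Lazard elimination with the idea of Tilson's delay theorem. The use of Grunewald–Segal [GS] follows [BS].

## 2. The invariant

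### 2.1. Presentations

In Sections 2–7, categories are finite and skeletal, their idempotents split, and composition is written from left to right. Thus an idempotent $e$ at an object $x$ factors as $e=pq$, with $p:x\to y$ and $qp=1_y$. We call $y$ the *image* of $e$, call $p$ a *retraction*, and write $y\le x$. This is a partial order, and $y=x$ only when $e=1$. If a composite $z\to x\to z$ is invertible, then $z\le x$; if also $z=x$, both factors are invertible.

Write $s^\omega$ for the idempotent power of an endomorphism $s$. We often use the following fact.

> $(*)$ A product of more than $|\operatorname{End}(x)|$ noninvertible endomorphisms of $x$ factors through an object $y<x$.

Indeed, two prefixes coincide, say $a=ab$. Then $a=ab^\omega$ and $b^\omega\ne1$.

A *$\mathcal C$-graph* $\Lambda$ is a finite directed graph in which each vertex $i$ has an object $t(i)$ as its *type*, and each edge $a:i\to j$ has a *label* $\lambda(a):t(i)\to t(j)$. Labels multiply along paths. The graph is *reduced* if every vertex has a loop with invertible label.

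Suppose $\mathcal C$ has a zero object. Then $X(\Lambda)$ denotes the shift of bi-infinite paths all of whose finite subpaths have nonzero label. Edges labelled zero and vertices of type zero may be discarded.

A *circuit* is a nonempty closed path $u$. Put $e_u=\lambda(u)^\omega$. Call $\Lambda$ *full* if:

- **(F1)** every nonzero object is the image of some $e_u$;
- **(F2)** for circuits $u$ at $i$ and $v$ at $j$, every nonzero morphism $e_use_v$ labels a path from $i$ to $j$.

For a reduced graph this says that every nonzero object is $\le$ some vertex type, and that every nonzero morphism $t(i)\to t(j)$ labels a path from $i$ to $j$.

Call $\mathcal C$ *disjunctive* if for distinct parallel morphisms $s,s'$ there are $a,b$ such that exactly one of $asb$, $as'b$ is zero. A **presentation** of $X$ consists of a disjunctive category $\mathcal C$ and a reduced full $\mathcal C$-graph $\Lambda$ with $X(\Lambda)$ flow equivalent to $X$.

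### 2.2. Matrices and torsion

Let $\mathbb Z\mathcal C(x,y)$ be the free abelian group on the nonzero morphisms $x\to y$, with the zero morphism identified with $0$. Matrices have rows and columns indexed by finite families of objects. The $(i,j)$ entry of $A_\Lambda$ is the sum of the labels of the edges $i\to j$. Put $M_\Lambda=I-A_\Lambda$. An invertible matrix on a family has a class in $K_1(\mathbb Z\mathcal C)$, the $K_1$-group of the ring $\bigoplus_{x,y}\mathbb Z\mathcal C(x,y)$.

Regard a square matrix $M:P\to P$ as a complex in degrees 1 and 0. A chain map $f:M\to M'$ is a pair $(f_1,f_0)$ with $Mf_0=f_1M'$. A homotopy replaces it by $(f_1+Mh,\ f_0+hM')$. An isomorphism $F:M\oplus I\to M'\oplus I$ *represents* the homotopy class of its $(M,M')$ component.

**Lemma 2.1.** *Let $f:M\to M'$ be a homotopy equivalence of matrices on $P,P'$.*

*(a) There are $\xi,\eta$ with $\xi f_0+\eta M'=I$ such that*
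$$\Theta=\begin{pmatrix}M&f_1\\-\xi&\eta\end{pmatrix}$$
*is invertible. The map $f$ is represented by an isomorphism $M\oplus I_{P'}\to I_P\oplus M'$.*

*(b) The class $\tau(f)=[F_0F_1^{-1}]\in K_1(\mathbb Z\mathcal C)$ does not depend on the representing isomorphism $F$, and is additive under composition.*

*Proof.* The mapping cone $P\to P\oplus P'\to P'$, with maps $(M,f_1)$ and $\binom{-f_0}{M'}$, is split exact. Take $(-\xi,\eta)$ to be a section. Then $\Theta$ is invertible, and the required isomorphism is
$$F_1=\Theta,\qquad F_0=\begin{pmatrix}I&0\\-\xi&I\end{pmatrix}\begin{pmatrix}I&f_0\\0&I\end{pmatrix}.$$

The class $[F_0F_1^{-1}]$ is additive in $F$. For (b) it therefore suffices to consider $F:M\oplus I_Q\to M\oplus I_{Q'}$ representing the identity. After adding $I_P$ to both sides we have $Q\cong Q'$, and we identify them. Now $F$ is homotopic to the identity of $\widetilde M=M\oplus I_Q$. Hence $F_1=I+\widetilde Mh$ and $F_0=I+h\widetilde M$, and such matrices have equal classes in $K_1$. ∎

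We call $\tau(f)$ the *torsion*. Gaussian elimination of an identity diagonal block uses only elementary matrices, so it has torsion zero.

### 2.3. Simple and oriented equivalences

For a nonzero object $y$ put $G_y=\operatorname{Aut}(y)$. Let $\rho_y(x)$ be the free abelian group on the retractions $x\to y$. It is a free right $\mathbb ZG_y$-module. A morphism $s$ sends $p$ to $sp$ if this is a retraction, and to $0$ otherwise. This is the Schützenberger representation. It induces
$$\det\nolimits_y:K_1(\mathbb Z\mathcal C)\to K_1(\mathbb ZG_y).$$
A homotopy equivalence $f$ is **simple** if $\det_y\tau(f)=0$ for all nonzero $y$.

For an endomorphism $s$, the element $s(1-s^\omega)$ is nilpotent, so
$$\nu(s)=1-s(1-s^\omega)$$
is a unit. We have $\det_y\nu(s)=0$. Indeed, $s(1-s^\omega)$ kills the span of the retractions fixed by $s^\omega$. On the quotient it acts as the nilpotent partial map $p\mapsto sp$ of a free $G_y$-set. So $\rho_y(\nu(s))$ is unitriangular in a suitable basis.

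Let $z$ be a maximal nonzero object. Let $\Lambda_z$ consist of the vertices of type $z$ and the edges between them with invertible labels. Call $z$ a **cycle object** if $\Lambda_z$ contains exactly one simple cycle.

Let $\varepsilon_z$ be $\rho_z$ followed by the augmentation $\mathbb ZG_z\to\mathbb Z$. Then $\varepsilon_z(A_\Lambda)$ is the adjacency matrix of $\Lambda_z$. For a cycle object, $\operatorname{coker}\varepsilon_z(M_\Lambda)$ is infinite cyclic, generated by the common class of the vertices on the cycle. A homotopy equivalence is **oriented** if it preserves this generator for every cycle object.

We write $\Lambda\simeq\Lambda'$ when the algebraic condition of Theorem A holds. This is an equivalence relation on full graphs.

## 3. Moves

We use the following moves, their inverses, and their left–right mirror images. They make sense without a zero object.

- **(E)** Delete a vertex $n$ that has no loops. Replace each path $i\to n\to j$ by an edge with the same label.
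- **(L)** Suppose $n$ has exactly one loop, labelled $s$, and every other edge entering $n$ has a label $\alpha$ with $\alpha s^\omega=\alpha$. Relabel the loop by $ss^\omega$.

**Lemma 3.1.** *Moves preserve the flow class of $X(\Lambda)$, the set of images of the idempotents $e_u$, condition (F2), and the cycle objects. They induce simple oriented equivalences.*

*Proof.* Move (E) passes to the first return system of a clopen set meeting every orbit. Move (L) preserves the label of every path that starts away from $n$ or with sufficiently many copies of the loop. Every finite piece of a bi-infinite path lies in such a path, so (L) preserves $X(\Lambda)$.

Let $u=ab$ and $u'=ba$ be rotations of a circuit. Choose $k$ with $\lambda(u)^k$ and $\lambda(u')^k$ idempotent. The labels of $u^ka$ and $bu^{2k-1}$ are inverse isomorphisms between $e_u$ and $e_{u'}$. So (F1) and (F2) may be tested after rotating circuits. Every circuit can be based away from $n$, except powers of the loop in (L). For those, $e_u$ is unchanged, and we may prefix a path by a high power of the loop. This proves the assertions about circuits.

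Move (E) eliminates $n$ from $\Lambda_z$ if it belongs to it, and otherwise leaves $\Lambda_z$ unchanged. Move (L) leaves $\Lambda_z$ unchanged.

On matrices, (E) is Gaussian elimination. The resulting map from the new complex to the old is the coordinate inclusion in degree 0, so it is oriented. For (L), the old matrix is the new one with column $n$ multiplied by $\nu(s)$, because $\alpha\nu(s)=\alpha$ and $(1-ss^\omega)\nu(s)=1-s$. This equivalence is simple. It is oriented because $\varepsilon_z(\nu(s))$ is the identity. ∎

Move (E) and its inverse give the usual operations.

- We can subdivide an edge along any factorization of its label.
- We can in-split a vertex $n$. Route each class of incoming edges through a new vertex joined to $n$ by an identity edge, and then eliminate $n$. Out-splitting is the mirror image.
- We can pass to the line graph, by subdividing all edges and eliminating the old vertices. Iteration gives the higher block graphs.

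We also need to **push an edge $a:i\to j$ forward**. Let $s=\lambda(a)$.

If $i\ne j$, in-split $j$ so that one copy is entered only by $a$, and eliminate that copy. This replaces $a$ by edges labelled $s\lambda(b)$, one for each edge $b$ leaving $j$. Thus
$$M^{\rm new}=(I+sE_{ij})M.\tag{1}$$

If $i=j$, choose $\ell\ge3$ with $s^\ell=s^\omega=pq$, where $qp=1_y$, and put $h=qsp\in\operatorname{Aut}(y)$. Split as before. The copy entered by $a$ now has a single loop, labelled $s$. Push its other incoming edge $\ell-1$ times and apply (L). Both edges entering the copy then have labels ending in $q$. Route them through a new vertex $n$ of type $y$, and eliminate the copy. The result is:

- the loop $a$ is removed;
- for each edge $b\ne a$ leaving $i$, there are new edges from $i$ labelled $s^k\lambda(b)$ for $1\le k<\ell$, and one from $n$ labelled $q\lambda(b)$, all ending where $b$ ends;
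- there is an edge $i\to n$ labelled $p$, and a loop at $n$ labelled $h$.

Put $\gamma=1+s+\dots+s^{\ell-1}$. Using $qs=hq$ and $\gamma(1-s)=1-pq$, one computes
$$M^{\rm new}=U\begin{pmatrix}M&0\\-q&1\end{pmatrix}.\tag{2}$$
Here $-q$ stands in column $i$, and $U$ acts on rows $i,n$ by
$$\begin{pmatrix}\gamma&-p\\q&1-h\end{pmatrix}
=\begin{pmatrix}1&0\\hq&1\end{pmatrix}
\begin{pmatrix}1&-p\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\q(1-\gamma)&1\end{pmatrix}
\begin{pmatrix}\nu(s)^{-1}&0\\0&1\end{pmatrix}.$$
Pushing *backward* is the mirror image.

**Lemma 3.2.** *A vertex $i$ without invertible loops can be removed by moves, at the cost of adding vertices of types $<t(i)$. Every graph can be moved effectively to a reduced graph.*

*Proof.* Give each loop at $i$ weight 1, and let weights add under concatenation. Repeatedly push a loop of least weight forward. The new loops at $i$ have greater weight, and the new vertices have smaller type. Eventually every loop at $i$ has weight greater than $|\operatorname{End}(t(i))|$. By $(*)$, each can be subdivided through a smaller type. Now eliminate $i$.

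This replaces one vertex by finitely many of strictly smaller type. As the poset of objects is finite, repetition terminates. ∎

**Lemma 3.3.** *Let $\mathcal Y$ be a set of nonzero objects, closed under passing to smaller nonzero objects. The common kernel of the maps $\det_y$, $y\in\mathcal Y$, on $K_1(\mathbb Z\mathcal Y)$ is generated by the classes $[\nu(s)]$, with $s$ an endomorphism in $\mathcal Y$.*

*Proof.* Induct on $|\mathcal Y|$. Let $[U]$ be in the kernel and let $y$ be maximal in $\mathcal Y$. Then $\rho_y(U)$ is the block of type $y$ with its noninvertible terms deleted. After stabilizing and multiplying by elementary matrices, we may assume $\rho_y(U)=I$.

Regard $I-U$ as the signed adjacency matrix of a graph over $\mathcal C\times\{\pm1\}$. No nonempty path between vertices of type $y$ has invertible label. Remove these vertices one at a time by Lemma 3.2. Labels of paths between the remaining ones are unchanged, so this can be continued.

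The matrix identities in Lemma 3.1 also hold with signs. So $[U]$ changes only by classes of units $1\mp s(1-s^\omega)$. These units are $\nu(s)$ and $\nu(s^2)\nu(s)^{-1}$. The resulting matrix has types in $\mathcal Y\setminus\{y\}$, and induction applies. ∎

## 4. Existence and invariance

### 4.1. Existence of presentations

Let $S$ be the syntactic semigroup with zero of the sofic shift $X$. Its elements are classes of nonempty words with the same contexts in the language of $X$, and forbidden words are zero. It is finite and computable.

Let $\mathcal C$ be a skeleton of its Karoubi envelope, whose objects are the idempotents $e$ and whose morphism sets are the sets $eSe'$. Distinct elements of $eSe'$ are separated by a context, which is admissible for just one of them. Extend that context far to both sides, keeping it admissible. As in $(*)$, every long product in $S$ has an idempotent factor. Cutting at these factors gives a separating context in the Karoubi envelope. So $\mathcal C$ is disjunctive.

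Adjoin a new identity $1$ to $S$, and hence a new largest object to $\mathcal C$. Take one vertex of type $1$, with one loop for each letter, labelled by its class. This graph has shift $X$ and satisfies (F2). Every nonzero object of $\mathcal C$ is the image of some $e_u$. No loop is invertible, so Lemmas 3.1 and 3.2 turn it into a reduced full $\mathcal C$-graph.

### 4.2. Necessity in Theorem A

**Lemma 4.1.** *Suppose one directed graph carries two full labellings $\lambda,\lambda'$, in disjunctive categories $\mathcal C,\mathcal C'$, that define the same set of bi-infinite paths. Then the two labelled graphs are $\simeq$-equivalent.*

*Proof.* Apply Lemma 3.2 to the labelling $(\lambda,\lambda')$ in $\mathcal C\times\mathcal C'$. Each move projects to a move in both factors, and the two shifts remain equal. So we may assume that every vertex has a loop that is invertible in both labellings.

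Extend a finite path $w$ by these loops on both sides. Equality of the shifts shows that $\lambda(w)=0$ if and only if $\lambda'(w)=0$.

Let $w,\tilde w$ be parallel paths with $\lambda(w)\ne\lambda(\tilde w)$. Some context separates their labels. Composing with a retraction on the left and a section on the right, we may assume that this context starts and ends at vertex types. By fullness it is then given by paths. Hence $\lambda'(w)\ne\lambda'(\tilde w)$. The converse holds by symmetry.

Thus $\lambda(w)\mapsto\lambda'(w)$ and $0\mapsto0$ define multiplicative bijections
$$\mathcal C(t(i),t(j))\to\mathcal C'(t'(i),t'(j)).$$
Every object is $\le$ a vertex type, so splitting idempotents extends these to an equivalence $\theta$. It is an isomorphism because the categories are skeletal. The labellings $\theta\lambda$ and $\lambda'$ differ by isomorphisms at the vertices. So the cycle objects match, and the matrices are conjugate by a diagonal matrix of isomorphisms. This conjugation is simple and oriented. ∎

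In particular, over a disjunctive category we may delete from a full graph the edges that no point of its shift uses. Indeed, setting their labels to zero preserves the shift. It also preserves fullness, since $e_u\lambda(w)e_v\ne0$ implies $\cdots uuwvv\cdots\in X(\Lambda)$. Isolated vertices are removed by (E).

Now let $\Lambda,\Lambda'$ be presentations of flow equivalent shifts. By the Parry–Sullivan theorem [PS, BCE2], $X(\Lambda)$ and $X(\Lambda')$ are conjugate to towers over a common system, with locally constant heights $r,r'$. The tower of height $r+r'$ is a tower over each of them. It is obtained from either graph by passing to higher blocks and subdividing edges. So we may assume that the two shifts are conjugate, and we identify both with one system $(X,\sigma)$.

Let $\mathcal P,\mathcal P'$ be the two time-zero partitions of $X$. For a clopen partition $\mathcal Q$, let $\Omega(\mathcal Q)$ have the atoms as vertices, with an edge $Q\to Q'$ when $Q\cap\sigma^{-1}Q'\neq\varnothing$. If $\mathcal Q$ refines $\mathcal P$, label the edges leaving $Q$ by $\lambda(x_0)$, where $x\in Q$.

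The graph $\Omega(\mathcal P)$ is the line graph of $\Lambda$ with its unused parts deleted. Suppose that $\mathcal Q'$ lies between $\mathcal Q$ and $\mathcal Q\vee\sigma^{\pm1}\mathcal Q$, and that itineraries identify $X$ with $X(\Omega(\mathcal Q))$. Then $\Omega(\mathcal Q')$ arises from $\Omega(\mathcal Q)$ by splitting and deleting unused edges, and itineraries again identify its shift with $X$.

Choose $n$ and then $m$ so that $\bigvee_{|k|\le n}\sigma^k\mathcal P$ refines $\mathcal P'$ and is refined by $\mathcal Q=\bigvee_{|k|\le m}\sigma^k\mathcal P'$. We reach $\mathcal Q$ from $\mathcal P$ by such steps, joining first the translates of $\mathcal P$ and then those of $\mathcal P'$, one at a time. We also reach it from $\mathcal P'$. Lemma 4.1, applied to the two labellings of $\Omega(\mathcal Q)$, gives $\Lambda\simeq\Lambda'$. ∎

## 5. Realizing elementary matrices

Fix $\mathcal C$ and its set of cycle objects. Call the other nonzero objects *ample*. They form a set $\mathcal Y$ as in Lemma 3.3.

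A vertex is *ample* if its type is. A nonzero morphism is *ample* if it factors through an ample object. The ample morphisms span an ideal $\mathcal J$. A nonzero morphism that is neither ample nor invertible is *thin*.

In a reduced full graph, each cycle object $z$ is the type of exactly one vertex. That vertex has exactly one invertible loop, and by fullness its label generates $G_z$.

Mark one invertible loop, with label $g_i$, at every vertex $i$. Call the other edges *free*. Pushing a free edge $i\to j$ labelled $s$ replaces it by one labelled $sg_j$ (forward) or $g_is$ (backward). Apart from this it only adds edges and vertices, and the graph stays reduced. So a free edge can be moved throughout its double coset $\langle g_i\rangle s\langle g_j\rangle$, and no double coset is ever lost.

**Lemma 5.1.** *Suppose a path from $i$ to $j$ contains a free edge and has label $s\ne0$. After any pushes of free edges, further such pushes produce a free edge $i\to j$ labelled $s$.*

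*Proof.* Induct on the number of free edges in the path. The case of one was just noted. Otherwise cut the path to write $s=s_1s_2$, and obtain free edges in the double cosets of $s_1$ and $s_2$.

If these edges are distinct, move them to $s_1$ and $s_2$ and push the first forward. If they coincide, they form a loop and $s_2=g_i^as_1g_i^b$. Move the loop to $r=s_1g_i^a$ and push it. Since $\ell\ge3$, this creates a loop labelled $r^2g_i$, which lies in the double coset of $s$. ∎

Call a graph *rich* if it is reduced and full and has at least two vertices of each ample type. Every reduced full graph can be made rich by pushes.

- If $y$ is not maximal, it is the image of an idempotent $e\neq1$ at some vertex type. Produce a free loop labelled $e$ and push it. This creates a vertex of type $y$, and can be repeated.
- If $y$ is maximal and ample and has only one vertex, that vertex has a free invertible loop. Push it.

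Let $\mathcal E$ be the group generated by the matrices $I+sE_{ij}$, where $s$ is a morphism, $i\ne j$, and at least one of $i,j$ is ample. Write $M\approx M'$ if $M'\in\mathcal EM\mathcal E$ after adding identity blocks of ample types and reindexing.

Let $W$ be an invertible matrix with ample indices. By Whitehead's lemma, multiplying the corresponding rows of $M$ by $W$ gives a matrix $\approx M\oplus W$. Its $\approx$-class depends on $W$ only through $[W]\in K_1(\mathbb Z\mathcal Y)$.

A rich graph is *saturated* if in each entry of $A-I$ every ample morphism of the relevant types has coefficient at least 2.

**Lemma 5.2.** *A rich graph can be saturated by pushing non-loop edges incident with ample vertices. Its matrix then stays in $\mathcal EM\mathcal E$.*

*Proof.* Let $a,b$ be consecutive free edges meeting at $j$, one of which is a non-loop edge incident with an ample vertex. Push that edge towards the other as many times as the order of $g_j$. This restores it, removes nothing, and adds edges labelled $\lambda(a)g_j^m\lambda(b)$ for all $m$. Call this *joining* $a$ and $b$. It can be repeated at will.

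Let $n$ be ample. Some path labelled $1$ leads from $n$ to another vertex of the same type. Its first non-loop edge $a:n\to j$ has a right invertible label. Hence, for $k\ne n$, every nonzero $s:t(n)\to t(k)$ equals $\lambda(a)\lambda(w)$ for a path $w$ from $j$ to $k$ passing through $n$.

By joining, turn each passage of $w$ through $n$ into a single edge. Then join $a$ to the successive free edges of the resulting path. Absorb any final marked loops by pushing the new copies. This adds arbitrarily many edges $n\to k$ labelled $s$.

The mirror argument gives arbitrarily many edges $k\to n$ with any nonzero label. Finally, factor an ample morphism $t(i)\to t(k)$ through the type of an ample vertex $n\ne i$. If $n=k$ we are done. Otherwise join edges $i\to n\to k$. ∎

**Proposition 5.3.** *Rich graphs with $M_\Lambda\approx M_{\Lambda'}$ have flow equivalent shifts.*

*Proof.* In a saturated graph, subdivide an identity loop at an ample vertex $j$ by a new vertex $n$ of the same type, and push the edge $n\to j$ forward. The result is rich, and its matrix lies in $\mathcal E(M\oplus1)\mathcal E$. By this and Lemma 5.2, we may assume that both graphs are saturated, have the same vertices, and satisfy $K'\in\mathcal EK\mathcal E$, where $K=A-I$ and $K'=A'-I$.

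The intermediate matrices in this equivalence may have negative entries. We handle them by adding new vertices. Let $R$ be a family with one new vertex of each ample type. For $L\equiv K\pmod{\mathcal J}$ put
$$\Phi(L;a,b)=\begin{pmatrix}L+ab&a\\b&I_R\end{pmatrix}.$$
Call $(a,b)$ *large* if every ample morphism has positive coefficient in every entry of $a$, $b$ and $L+ab$ in which it can occur. Large pairs exist, because ample morphisms factor through $R$. For a large pair, $I+\Phi(L;a,b)$ is the adjacency matrix of a $\mathcal C$-graph.

By (1), adding a morphism to an entry of $a$ or $b$ is a push, and it preserves largeness. Two large pairs are both connected in this way to their sum. So the flow class of this graph depends only on $L$.

For a generator $E=I+sE_{ij}$ of $\mathcal E$ we have
$$\Phi(EL;Ea,b)=(E\oplus I)\,\Phi(L;a,b).$$
For sufficiently large $a,b$, both pairs are large and this is a push. The same holds for right multiplication. Hence the flow class depends only on $\mathcal EL\mathcal E$.

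It remains to connect $\Lambda$ to such a graph. Choose a vertex $j_y$ of each ample type $y$. Let $J$ be the matrix with rows indexed by $R$, identity entries at $(y,j_y)$, and zeros elsewhere. Put $\Delta=I-2J^{\mathsf T}J$, a diagonal matrix of signs. Subdivide an identity loop at each $j_y$ by the corresponding vertex of $R$. Then twice push forward an identity edge from that vertex to $j_y$. This turns $K$ into
$$\begin{pmatrix}K-J^{\mathsf T}J&J^{\mathsf T}\\2JK-J&I\end{pmatrix}=\Phi(\Delta K;\,J^{\mathsf T},\,2JK-J).$$

Only the upper right block can fail to be large. Add all morphism multiples of the rows $j_y$ to the other old rows. Then add to each row $j_y$ the row of another old vertex of type $y$. These operations are pushes, and they decrease no coefficient because ample rows are nonnegative. We reach $\Phi(E\Delta K;a,b)$ with $E\in\mathcal E$ and $(a,b)$ large.

Do the same for $K'$. Since $\Delta$ normalizes $\mathcal E$, we have $\Delta K'\in\mathcal E\Delta K\mathcal E$. ∎

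## 6. Sufficiency in Theorem A

Identify the two categories by $\theta$, and let $f:M\to M'$ be simple and oriented. By Section 5 and Lemma 3.1, we may assume that both graphs are rich. By Lemma 5.1, we may also assume that in each graph every double coset of thin morphisms contains the label of an edge. Pushes of free edges preserve both properties.

**Step 1: the cycles.** Let $z$ be a cycle object. Then $\rho_z(M)=1-g$ and $\rho_z(M')=1-g'$, where $g$ and $g'$ each generate $G_z$. The pair $(a_1,a_0)=\rho_z(f)$ satisfies
$$(1-g)a_0=a_1(1-g').$$
Since $f$ is oriented, $a_0$ has augmentation 1. Since $f$ is simple, so does $a_1$.

The augmentation ideal is $\mathfrak a=(1-g)$, so a homotopy makes $a_1=1$. Then $1-g\equiv1-g'\pmod{\mathfrak a^2}$. As $\mathfrak a/\mathfrak a^2\cong G_z$, we get $g=g'$. Now $a_0-1$ is killed by $1-g$, so it is a multiple of $\sum_{h\in G_z}h$. Its augmentation is zero, so $a_0=1$.

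We may thus assume that $\rho_z(f)$ is the identity for every cycle object $z$.

**Step 2: the thin morphisms.** Use bars for reduction modulo $\mathcal J$, which leaves only the cycle vertices. The thin morphisms span an ideal $\mathcal N$ of the resulting matrix ring. It is nilpotent by $(*)$, since a long product visits some object many times.

The *depth* of a thin morphism is the largest number of thin factors into which it can be decomposed. Thus $\mathcal N^k$ is spanned by the thin morphisms of depth at least $k$. With $g=\operatorname{diag}(g_z)$, write
$$\bar M=1-g-N,\qquad\bar M'=1-g-N',$$
where $N,N'$ are the sums of the labels of the thin edges.

Suppose $\bar f_1=1+u$ and $\bar f_0=1+v$ with $u,v\in\mathcal N^k$. Step 1 gives this for $k=1$. We achieve it for $k+1$ by pushes. The chain map equation gives
$$N'-N\equiv u(1-g)-(1-g)v\pmod{\mathcal N^{k+1}}.\tag{3}$$

Let $H_k$ be the directed graph whose vertices are the thin morphisms of depth $k$, with arcs $s\to sg$ and $s\to gs$. Its components are the double cosets, and each vertex has in-degree and out-degree two. Using the coefficients $u_s,v_s$ of $u,v$, define the integer 1-chain
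$$c(f)=\sum_s\bigl(-u_s\,[s\to sg]+v_s\,[s\to gs]\bigr).$$
It is additive under composition of such maps. By (3), its boundary is the depth-$k$ part of $N'-N$.

Regard the edges of depth $k$ as tokens on $H_k$. A push moves one token along one arc, and all other thin edges it creates are deeper. By (1) and (2), a forward push at $s$ gives a simple oriented equivalence with reduction $(1-s,\,1)$. A backward push gives one with reduction $(1,\,(1-s)^{-1})$. In both cases the associated chain is the arc traversed.

Let $\mathbf 1$ be the sum of all arcs, which has boundary zero. Choose $m>0$ so that $c(f)+m\mathbf1$ is positive on every arc. We claim that this chain is realized by moving the tokens of $N$.

In each component, take every arc with its multiplicity. Add a new vertex with $N_s$ arcs to $s$ and $N'_s$ arcs from $s$. The resulting graph is balanced by (3). It is connected because the component contains a token. Cutting an Euler circuit at the new vertex gives one walk for each token. This proves the claim. In the same way, $m\mathbf 1$ is realized by moving the tokens of $N'$.

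Perform both sequences of pushes and transport $f$ along them. The new equivalence has chain
$$-(c(f)+m\mathbf1)+c(f)+m\mathbf1=0,$$
so its $u,v$ lie in $\mathcal N^{k+1}$. After finitely many rounds, $\bar f_1=\bar f_0=1$.

**Step 3: reduction to an ample unit.** Write the vertex families as $Z\oplus Y$ and $Z\oplus Y'$, where $Z$ consists of the cycle vertices. The $ZZ$ block of $f_0$ is $I+ab$, where $a:Z\to Q$ and $b:Q\to Z$ for some ample family $Q$. Add $I_Q$ to $M,M',f_1,f_0$. The identity
$$\begin{pmatrix}I&-a\\0&I\end{pmatrix}\begin{pmatrix}I+ab&0\\0&I\end{pmatrix}\begin{pmatrix}I&0\\b&I\end{pmatrix}=\begin{pmatrix}I&-a\\b&I\end{pmatrix}$$
shows that multiplication by elements of $\mathcal E$ makes this block $I$. Further elements of $\mathcal E$ clear the off-diagonal blocks. Treat $f_1$ likewise.

Changing $M,M'$ correspondingly within their $\approx$-classes, we obtain $f_i=I_Z\oplus\varphi_i$, with the same torsion. The chain map equation now says
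$$M=\begin{pmatrix}\mu&\alpha\\\varphi_1\beta&B\end{pmatrix},\qquad M'=\begin{pmatrix}\mu&\alpha\varphi_0\\\beta&B'\end{pmatrix},\qquad B\varphi_0=\varphi_1B'.$$

Cancelling the two identity blocks in the cone of $f$ leaves the cone of $\varphi:B\to B'$. So $\varphi$ is a homotopy equivalence. Let $\Theta,\xi,\eta$ be given by Lemma 2.1(a) for $\varphi$. All indices of $\Theta$ are ample. Define $L$ and compute:
$$L=\begin{pmatrix}\mu&\alpha&0\\0&I&-\varphi_0\\\beta&0&B'\end{pmatrix},\qquad (I\oplus\Theta)L=\begin{pmatrix}\mu&\alpha&0\\\varphi_1\beta&B&0\\\eta\beta&-\xi&I\end{pmatrix}.$$
Eliminating the identity block gives $M'$ from the first matrix and $M$ from the second. Hence
$$M\approx M'\oplus\Theta.\tag{4}$$

Consider the chain maps $M\to(I\oplus\Theta)L\to L\to M'$. The first is the coordinate inclusion. The second is $(I\oplus\Theta,I)$. The third drops the middle coordinate in degree 1, and is $(x_1,x_2,x_3)\mapsto(x_1,x_2\varphi_0+x_3)$ in degree 0. Their composite is $f$, and the outer two are Gaussian eliminations. Thus $\tau(f)=-[\Theta]$.

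**Step 4: removing the unit.** Since $f$ is simple, Lemma 3.3 gives
$$[\Theta]=\sum_i[\nu(s_i)]-\sum_j[\nu(s'_j)]\quad\text{in }K_1(\mathbb Z\mathcal Y),$$
with $s_i,s_j'$ nonzero endomorphisms of ample objects. By (4), the matrices of our two rich graphs satisfy
$$M\oplus\bigoplus_i\nu(s_i)^{-1}\approx M'\oplus\bigoplus_j\nu(s'_j)^{-1}.$$

For any such $s$, we can saturate a rich graph and push a free loop labelled $s$. By (2), this replaces its matrix $M$ by one that is $\approx M\oplus\nu(s)^{-1}$, and the graph stays rich. So both sides above are realized, up to $\approx$, by moves. Proposition 5.3 completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

We use three published results.

1. **Grunewald–Segal** [GS, Algorithms A and B]. Given a linear algebraic group over $\mathbb Q$ by equations, one can compute finitely many generators of its group of integer points. Given also a rational linear action and two rational vectors, one can decide whether an integer point carries the first to the second, and find one if so.
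2. **Braun–Coulangeon–Nebe–Schönnenbeck** [BCNS]. One can compute a finite presentation, with explicit generators, of the unit group of an order in a semisimple $\mathbb Q$-algebra. (The semisimple case follows from the simple case by passing to a subgroup of finite index in a product.)
3. **Bass–Vaserstein stability** [V]. For a finite group $G$, one has $K_1(\mathbb ZG)=GL_4(\mathbb ZG)/E_4(\mathbb ZG)$.

By 2 and 3, we can compute a finite presentation of the abelian group $K_1(\mathbb ZG)$. The finitely many elementary generators are expressed in the computed generators by enumeration. The class of a given invertible matrix is also found by enumeration, since stably it is a word in these generators times a product of elementary matrices.

Compute presentations of the two shifts. There are finitely many isomorphisms $\theta$ matching the cycle objects. Fix one, and let $M,M'$ be the resulting matrices on $P,P'$. By Lemma 2.1, the homotopy equivalences are exactly the classes represented by solutions of
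$$(M\oplus I_{P'})F_0=F_1(I_P\oplus M'),\qquad F_0,F_1\in\mathcal B^\times,\tag{5}$$
where $\mathcal B=\operatorname{End}(P\oplus P')$.

The ring $\mathcal B$ is free of finite rank over $\mathbb Z$. Its units are the invertible integer matrices on $\mathcal B$ that commute with right multiplication. Thus (5) is an orbit problem as in 1. We decide whether it has a solution and find one, $F$, if so. We also compute generators of the stabilizer $\Gamma$ of $M\oplus I$. The solutions form the coset $\Gamma F$.

To each solution, and each element of $\Gamma$, assign its classes $\det_y\tau$ and its signs on the cokernels for the cycle objects. This gives a computable map $\chi$, compatible with composition, into the explicitly presented abelian group
$$\prod_{y}K_1(\mathbb ZG_y)\times\prod_{z\text{ cycle}}\{\pm1\}.$$
A simple oriented solution exists exactly when $\chi(F)\in\chi(\Gamma)$. This is decided by integer linear algebra. Theorem A finishes the proof. ∎

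## 8. Proof of Theorem C

The alphabet of $D_G$ consists of the edges $e$ of $G$ and their reverses $e^*$. A *walk* is a path in this doubled graph. It is *admissible* if cancelling factors $ee^*$ never produces a factor $ef^*$ with $e\neq f$. The admissible walks are the words of $D_G$.

### 8.1. The contracted graph

Call a vertex a *root* if its in-degree is at least two. Roots exist because $G$ is not a cycle. The edges entering non-roots form disjoint trees $T_v$, directed away from the roots $v$. Contracting the trees gives a graph $\hat G$ (compare [KM2, HK]). We identify paths of $\hat G$ with directed paths of $G$ between roots. The symbol $|p|$ always means length in the uncontracted graph.

Let $\mathcal S_G$ be the category whose objects are the roots. Its nonzero morphisms are the expressions $p^*q$, where $p,q$ are paths of $\hat G$ with a common source. They are multiplied by the rules $ee^*=1$ and $ef^*=0$. Erasing tree letters sends a walk $w$ to a morphism $\pi(w)$, which is nonzero exactly when $w$ is admissible.

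*Admissible walks with the same endpoints have the same contexts if and only if they have the same image under $\pi$.* One direction is clear. For the other, suppose $p^*q$ and $\tilde p^*\tilde q$ have the same contexts. Then $p\tilde p^*\tilde qq^*$ has the contexts of an identity. Since in-degrees in $\hat G$ are at least two, every non-identity morphism is killed by some composable edge on the left or reversed edge on the right. So $p\tilde p^*\tilde qq^*=1$. This forces $p=r\tilde p$ and $q=r\tilde q$ for a path $r$, and by symmetry $r$ is empty.

### 8.2. A conjugacy induces an isomorphism of contracted graphs

That the contracted graphs are isomorphic is known. We need the isomorphism explicitly, and construct it in the spirit of [CS].

Let $\phi:D_G\to D_H$ be a conjugacy such that $\phi$ and $\phi^{-1}$ have radius $m\ge1$. For each root $v$, choose an edge $e$ leaving it and put $u_v=(ee^*)^{2m}$. For an admissible walk $w$ between roots $v,v'$, let $\Psi(w)$ be the image under $\phi$ of the segment $u_vwu_{v'}$ of the point $\cdots u_vu_vwu_{v'}u_{v'}\cdots$. Then $|\Psi(w)|=|w|+8m$. Its first $3m$ letters depend only on $v$, and its last $3m$ only on $v'$.

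We claim that $\psi(\pi(w))=\pi(\Psi(w))$ and $\psi(0)=0$ define multiplicative bijections
$$\mathcal S_G(v,v')\to\psi(1_v)\,\mathcal S_H\,\psi(1_{v'}).$$

- *Well defined.* Let $\pi(w)=\pi(\tilde w)$. Given a point containing $\Psi(w)$, apply $\phi^{-1}$, replace $w$ by $\tilde w$, and apply $\phi$. This replaces $\Psi(w)$ by $\Psi(\tilde w)$, so these words have the same contexts.
- *Injective.* If $\Psi(w)$ and $\Psi(\tilde w)$ have the same contexts, the reverse argument shows that $u_v^2wu_{v'}^2$ and $u_v^2\tilde wu_{v'}^2$ do.
- *Multiplicative.* If $w\tilde w$ is admissible, then $\Psi(w)\Psi(\tilde w)=\Psi(wu_{v'}^2\tilde w)$. If $\Psi(w)\Psi(\tilde w)$ is admissible, the inverse block code shows that $wu_{v'}^2\tilde w$ is.
- *Surjective.* Let $U_v$ be the value of $\Psi$ on the empty walk at $v$. If $\pi(w')\neq0$ lies in the target set, then $\cdots U_vU_vw'U_{v'}U_{v'}\cdots\in D_H$. Its preimage gives a walk $w$ with $\Psi(w)=U_vw'U_{v'}$.

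Write the idempotent $\psi(1_v)$ as $a_v^*a_v$, where $a_v$ is a path starting at a root $\theta(v)$. Then $\theta(s)=a_v\psi(s)a_{v'}^*$ is a fully faithful functor $\mathcal S_G\to\mathcal S_H$.

The only isomorphisms in these categories are identities, so $\theta$ is injective on objects. By symmetry the numbers of roots agree, so $\theta$ is an isomorphism. Paths are exactly the right invertible morphisms, edges are the indecomposable ones among them, and $p^*$ is the unique right inverse of $p$. Hence $\theta$ comes from a graph isomorphism $\hat G\to\hat H$.

### 8.3. Shortest walks recover the trees

Fix a root $o$. Let $p,q$ be nonempty paths of $\hat G$ from a root $v$ to $o$. Let $\delta(p,q)$ be the length of their longest common initial segment inside $T_v$.

Consider the tree of all directed paths of $G$ starting at $v$. Walks from $o$ to $o$ with image $p^*q$ correspond to walks in this tree from $p$ to $q$ that meet $T_v$. Their least length is therefore
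$$\ell(p,q)=|p|+|q|-2\delta(p,q).$$
We claim that there is a constant $\kappa$, independent of $v,p,q$, with
$$\ell(p,q)=\ell(\theta p,\theta q)+\kappa.\tag{6}$$

Choose fixed walks $\alpha,\beta$ with images $a_o,a_o^*$, so that $B(w)=\alpha\Psi(w)\beta$ is a closed walk at $\theta(o)$ whenever $w$ is an admissible closed walk at $o$. Then $\pi(B(w))=\theta(\pi(w))$, and $|B(w)|-|w|$ is constant.

Fix a nonempty closed directed path $c$ at $o$. For all $w$ beginning with $(c^*)^{2m}$ and ending with $c^{2m}$, the first and last $5m$ letters of $\Psi(w)$ are the same. Together with $\alpha$ and $\beta$, they give a fixed prefix $P$ and a fixed suffix $Q$ of $B(w)$.

Conversely, every admissible walk $Pw'Q$ equals $B(w)$ for some admissible closed walk $w$ at $o$. To see this, remove $\alpha,\beta$ and apply the inverse block code. The result is a word $u_owu_o$ with $m$ letters removed at each end. Re-encoding recovers the interior, and the outer $3m$ letters agree automatically.

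Fix $n>\max(|P|,|Q|)$ and put $s=(pc^n)^*(qc^n)$. The shortest walk with image $s$ begins with $(c^*)^n$ and ends with $c^n$. By the last two paragraphs, its length differs by a constant from the least length of a walk $Pw'Q$ with image $\theta(s)$.

The first of these lengths is $\ell(p,q)+2n|c|$. To find the second, work in the tree of directed paths of $H$. The walks $P$ and $Q$ alter only the terminal parts $\theta(c)^n$ of the two endpoints, in a way independent of $p,q$, and do not meet $T_{\theta(v)}$. So the second length is $\ell(\theta p,\theta q)$ plus a constant. This proves (6).

Take $p=q=er$, where $r$ is any path of $\hat G$ ending at $o$ and $e$ is an edge of $\hat G$ entering its source. Then $\ell(p,p)=2+2|r|$. The empty path $r$ gives $\kappa=0$. Hence $|r|=|\theta r|$ for all such $r$. By strong connectivity and (6), it follows that
$$|e|=|\theta e|,\qquad\delta(e,f)=\delta(\theta e,\theta f)$$
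for all edges $e,f$ of $\hat G$ with a common source.

These data determine $G$. Subdivide each edge $e$ of $\hat G$ into $|e|$ edges. Then, for edges $e,f$ with a common source, identify their initial segments of length $\delta(e,f)$. This produces every edge of $G$, because $G$ has no sinks. So $\theta$ extends to an isomorphism $G\to H$. The converse implication is immediate. ∎
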